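\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}
\parindent0 in
\parskip 1 em
\title{On the Growth of Noether-Lefschetz Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $S$ be a smooth connected quasi-projective variety of dimension $rq$. Let $\mathbb V$ be a polarized integral variation of Hodge structure of weight two on $S$, with Hodge numbers $(q,p,q)$ and rank $b=p+2q$. Let $(V_\Z,Q)$ be a fiber, with $Q$ positive on Hodge classes. Let $c_q$ be the top Chern form of $F^2$ for the Hodge metric.

A rank $r$ lattice of Hodge classes at $s$ stays Hodge on a set defined by $rq$ holomorphic equations. We call it \emph{transverse} if $s$ is a nondegenerate solution. Let $N(n)$ be the number of pairs $(s,P)$, where $P$ is a primitive transverse lattice at $s$ of discriminant at most $n$. For a positive definite $r\times r$ matrix $M$, let $N(M)$ be the number of pairs consisting of a point $s$ and a basis, with Gram matrix $M$, of a primitive transverse lattice at $s$. Let $\mu_1(M)\le\dots\le\mu_r(M)$ be the successive minima, measured as lengths. We call a sequence $(M_n)$ \emph{expanding} if each $M_n$ is primitively represented by $V_\Z$ and $\mu_1(M_n)\to\infty$.

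Tayou and Tholozan~\cite{TT} found the asymptotics of both counts over relatively compact subsets of $S$, in terms of a constant $a_0>0$ and numbers $a(M)$ recalled below. They conjectured in \cite[\S1.2.1]{TT} that the same asymptotics hold over all of $S$. We prove the conjecture for the first count in general, and for the second under the conditions of Theorem~\ref{t2}.

\begin{theorem}\label{t1}
For all $q\ge1$ and $1\le r\le p$,
\[
\lim_{n\to\infty}\frac{N(n)}{n^{b/2}}=a_0\int_S c_q^r .
\]
\end{theorem}

\begin{theorem}\label{t2}
Let $rq<p$ and let $(M_n)$ be expanding. Then
\[
\lim_{n\to\infty}\frac{N(M_n)}{a(M_n)}=\int_S c_q^r
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $q=1$;
\item[(ii)] $r=1$, and $Q$ has no rational isotropic subspace of dimension $p$ (for instance, $p>2q$);
\item[(iii)] $r\ge2$, and $\mu_{r-1}(M_n)\ge(\log\det M_n)^{50q^2}$.
\end{enumerate}
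\end{theorem}

These results extend the theorem of Tayou~\cite{T}, which is the case $q=r=1$. The inequalities $r\le p$ and $rq<p$ are those of \cite{TT}. We have not been able to remove the extra conditions in (ii) and (iii). Without them, the next theorem still gives the predicted upper bound up to a power of a logarithm.

Now let $S\subset\mathbb P^N$ have any dimension $d\ge rq$, and let $\omega_0$ be the Fubini-Study form. The primitive embeddings of $M$ by Hodge classes form a scheme finite over $S$~\cite{CDK}. Let $Z(M)$ be the push-forward to $S$ of the sum of its generically reduced components of dimension $d-rq$.

\begin{theorem}\label{t3}
Under the hypotheses of Theorem~\ref{t2} on $Q$ and $(M_n)$,
\[
\lim_{n\to\infty}\frac{\deg Z(M_n)}{a(M_n)}=\int_S c_q^r\wedge\omega_0^{d-rq}.
\]
If $q\ge2$ and $p>2r$, then for every $M$ the set of points whose Hodge lattice represents $M$ has total degree
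\[
O\big((\det M)^{(b-r-1)/2}\log^{2q}(2\det M)\big),
\]
where components of all dimensions are counted.
\end{theorem}

Urbanik~\cite{U} asked for the asymptotics of such degrees when $r=1$. For surfaces of degree at least five in $\mathbb P^3$ and classes of norm $u\nu^2$, with $u$ fixed, he obtained the exponents $b-2$ and $b+2q-2$ in $\nu$ as lower and upper bounds. These surfaces have $p>2q$. So Theorem~\ref{t3} shows that $b-2$ is the true exponent, and gives an asymptotic formula for the generically reduced components of expected codimension.

The integrals above are finite and rational. This is the principle behind the result of Lu and Natsukawa~\cite{LN} for the Weil-Petersson metric; see also \cite{LS,LD,CKS,Ko}. Curvature in Hodge theory is dominated by the Poincar\'e metric, in which loops around the boundary are short, so the boundary contributes nothing to a Chern-Weil integral. We use this principle in two ways to show that Hodge classes do not concentrate at the boundary. When $q=1$, it shows that a B\'ezout bound is already exhausted by points in a compact set. In general, the shortness of the loops confines the Hodge classes near the boundary to a thin set, in which we count lattice points.

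\section{Preliminaries}

After a finite \'etale cover, which multiplies both sides of our formulas by its degree, the monodromy lies in a neat arithmetic subgroup $\Gamma$ of the identity component of $O(V_\R)$. Let $\bar S$ be a smooth projective compactification with simple normal crossing boundary. The local monodromy is unipotent. We write $A\ll B$ for $A=O(B)$, and $A\asymp B$ for $A\ll B\ll A$. We use the following known results.

\textbf{(A) Local equidistribution} \cite[Theorem 1.1 and \S1.2.1]{TT}. Let $\Omega$ be a relatively compact open set, with boundary of measure zero, in a base of dimension $rq$. If $r\le p$, the part of $N(n)$ over $\Omega$ is $(a_0\int_\Omega c_q^r+o(1))n^{b/2}$. If $rq<p$ and $(M_n)$ is expanding, the part of $N(M_n)$ over $\Omega$ is $(\int_\Omega c_q^r+o(1))a(M_n)$.

Here $a(M)$ is a fixed multiple of the volume of the union of closed orbits attached to the primitive embeddings of $M$. Along an expanding sequence, the invariant probability measures on these unions converge to the Haar probability measure. Theorem 1.1 of \cite{TT} applies to every analytic subvariety, so $\mathbb V$ need not be simple. By Sard's theorem, allowing degenerate isolated solutions does not change the limits.

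\textbf{(B) Chern-Weil integrals} \cite[\S5]{CKS}, \cite[\S5]{Ko}. A product of Chern forms of $F^2$ and smooth closed forms on $\bar S$ is integrable. Its integral is the corresponding intersection number of the canonical extension. If $q=1$, this extension is pulled back from the ample Hodge bundle on the Baily-Borel compactification~\cite{Mu}.

\textbf{(C) The period map at the boundary.} Finitely many sets
\[
\Sigma=\{0\le{\rm Re}\,z_l\le1,\ {\rm Im}\,z_l\ge1\ (1\le l\le m)\}\times\bar\Delta^{d-m}
\]
cover $S$, where $e^{2\pi iz_l}$ are boundary coordinates. On $\Sigma$ the lifted period map is definable in $\R_{\rm an,exp}$, and the Hodge metrics lie in finitely many Siegel sets of $O(Q)$~\cite{BKT,BGST}. The period map is Lipschitz for the Poincar\'e metric, and it becomes proper after adding the boundary points with trivial local monodromy~\cite{G}. If $m\ge1$, a fixed flat vector has Hodge norm $O(\max_l{\rm Im}\,z_l)$. This last estimate is \cite[Theorem 5.21]{CKS} in weight two.

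\textbf{(D) Definable families} \cite{YC}. In a definable family of sets, the number of isolated points is bounded. If the sets have dimension at most $e$ and lie in a fixed cube, each is covered by $O(\epsilon^{-e})$ cubes of side $\epsilon$.

\textbf{(E) Siegel's formula} \cite{Si}, \cite[Chapters 5 and 6]{Ki}. Fix a positive definite lattice of rank $n$. Let $P$ be a positive definite integral lattice of rank $\rho\le n$ and covolume $D$. The number of primitive embeddings of $P$ is $O_\epsilon(D^{n-\rho-1+\epsilon})$. If $n\ge2\rho+3$, the number of all embeddings is $O(D^{n-\rho-1})$. If $b\ge2r+3$ and $M$ is primitively represented by $V_\Z$, then $a(M)\asymp(\det M)^{(b-r-1)/2}$.

The form $c_q^r$ is nonnegative, so (A) gives the lower bounds in Theorems~\ref{t1} and~\ref{t2}. It remains to prove the upper bounds.

\section{The case $q=1$}

\begin{proof}[Proof of Theorem~\ref{t2}(i)]
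Here the period map is an algebraic map to a locally symmetric variety $\mathcal X$ of dimension $p$. Let $\mathcal X^*$ be its Baily-Borel compactification, $\mathcal L$ the Hodge bundle and $\omega=c_1$. The primitive embeddings of $M_n$ by Hodge classes form a smooth variety $Z_n$ of dimension $p-r$, finite and unramified over $\mathcal X$.

By \cite{TT}, the currents $[Z_n]/a(M_n)$ converge on $\mathcal X$ to $\omega^r$. The measure $[Z_n]\wedge\omega^{p-r}$ is a fixed multiple of the image of the orbit measure in (A), and these measures lose no mass. Hence
\begin{equation}\label{deg}
\frac1{a(M_n)}\int_{Z_n}\omega^{p-r}\longrightarrow\int_{\mathcal X}\omega^p.
\end{equation}

Let $W\subset\bar S\times\mathcal X^*$ be the closure of the graph of the period map. It has codimension $p$. Choose a very ample bundle $\mathcal A=\mathcal H\boxtimes\mathcal L^e$ such that $\mathcal I_W\otimes\mathcal A$ is globally generated, and take $p$ very general sections of this sheaf. By Bertini's theorem their zero scheme is $W\cup W'$, generically reduced of pure dimension $r$, with no component over the boundary of $\mathcal X^*$. Moreover, for every $n$ they have only finitely many common zeros on $\bar S\times Z_n$ away from $W$.

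Put $\kappa=\binom pr e^{p-r}\mathcal H^r$. Applying (B) to resolutions of the components, we get
\begin{equation}\label{cw}
\int_S\omega^r+\int_{W'}\omega^r=\mathcal L^r\cdot\mathcal A^p=\kappa\int_{\mathcal X}\omega^p.
\end{equation}
By the refined B\'ezout theorem \cite[\S12.2]{F} and (B), the sections have at most $\kappa\int_{Z_n}\omega^{p-r}$ isolated common zeros on $\bar S\times Z_n$.

Over $S$, the set $W$ is the graph itself. So each pair counted by $N(M_n)$ is one of these isolated zeros. So is each transverse point over a relatively compact open subset $\Omega$ of the smooth locus of $(W'\setminus W)\cap(\bar S\times\mathcal X)$. By (A) and \eqref{deg},
\[
\limsup\frac{N(M_n)}{a(M_n)}+\int_\Omega\omega^r\le\kappa\int_{\mathcal X}\omega^p.
\]
Let $\Omega$ exhaust this locus and compare with \eqref{cw}.
\end{proof}

\section{Hodge classes near the boundary}

From now on we assume that the period map is proper. Extending $S$ as in (C) can only increase the counts, and does not change the integrals.

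Fix one $\Sigma$ and one Siegel set. After multiplying $V_\Z$ by a fixed integer, we may assume that it lies in an integral lattice
\[
\Lambda=\bigoplus_{l=1}^k(\Z e_l\oplus\Z f_l)\oplus\Lambda_k,
\]
the orthogonal sum of $k\le\min(p,2q)$ hyperbolic planes and an anisotropic lattice, adapted to the Siegel set. Let $\Lambda_i$ be obtained by omitting the first $i$ planes. Put $V_i=\Lambda_i\otimes\R$, and let $\pi_i$ be the projection to $V_i$. Let $x_l,y_l$ be the coordinates along $e_l,f_l$, so that $Q(v)=2\sum x_ly_l+Q(\pi_kv)$. Let $|v|$ be the Euclidean norm in a fixed basis adapted to this sum.

The metrics of the Siegel set have the form
\begin{equation}\label{red}
\|v\|^2=\sum_l\big(R_l^{-2}x_l(uv)^2+R_l^2y_l(uv)^2\big)+h_0(\pi_kuv).
\end{equation}
Here $R_1\gg\dots\gg R_k\gg R_{k+1}=1$. The form $h_0$ lies in a compact set of majorants of $Q|_{V_k}$. The element $u$ lies in a compact set of isometries that are block unitriangular for the order $e_1,\dots,e_k,V_k,f_k,\dots,f_1$. If $V_k=0$, one obtains this form by cutting the Siegel set in two and exchanging $e_k$ and $f_k$ on one part.

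We call such metrics \emph{reduced}, and we use the same word for the metrics they induce on $V_i=\langle e_1,\dots,e_i\rangle^\perp/\langle e_1,\dots,e_i\rangle$. Since $u$ is bounded and triangular,
\begin{equation}\label{diag}
\|v\|\asymp\max_l\big(|x_l|/R_l,\ R_l|y_l|,\ |\pi_kv|\big).
\end{equation}
The positive space $V^+=\{v:\|v\|^2=Q(v)\}$ is the space of real $(1,1)$ classes when the metric is a Hodge metric. Its vectors satisfy
\begin{equation}\label{pos}
x_l(uv)=R_l^2\,y_l(uv).
\end{equation}

By properness, the points with $R_1\le Y$ lie over a compact subset of $S$, where (A) applies. By (D), a given lattice is transverse at a bounded number of points of $\Sigma$. So it suffices to count the lattices, or bases, that are Hodge at some point with $R_1\ge Y$. We must show that their number, divided by $n^{b/2}$ or by $a(M_n)$, has an upper limit that tends to zero as $Y\to\infty$. We may assume $k,m\ge1$.

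The first lemma is a quantitative form of the finiteness in \cite{CDK,BGST}; related bounds appear in \cite{U}.

\begin{lemma}\label{box}
Take a reduced metric on $V_i$ and $v\in V^+$. If $y_l(v)=0$ for $i<l\le j$, then $\pi_jv$ lies in the positive space of $V_j$, and
\[
Q(\pi_jv)=Q(v),\qquad |v|\asymp|\pi_jv|\ll R_{j+1}\|v\|.
\]
Every $v\in\Lambda_i\cap V^+$ satisfies $|v|\ll\min(R_{i+1},\|v\|)\,\|v\|$.
\end{lemma}

\begin{proof}
For $l\le j$ we have $y_l(uv)=0$, and hence $x_l(uv)=0$ by \eqref{pos}. Thus $uv$ lies in $V_j$, and it is the image of $\pi_jv$ under the isometry induced by $u$. This gives the first assertion. For the second, take $j$ maximal. If $j<k$, then $y_{j+1}(v)$ is a nonzero integer, so $R_{j+1}\ll\|v\|$. If $j=k$, then $R_{j+1}=1$.
\end{proof}

Let $\Sigma'\subset\Sigma$ be the set where some ${\rm Re}\,z_l$ vanishes. It has real dimension $2rq-1$. The next lemma is where we use that the boundary loops are short.

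\begin{lemma}\label{loop}
Suppose that the metric at $z\in\Sigma$ is reduced. There is $z'\in\Sigma'$ with the following property. For each $v$ in one of $V_z^+$, $V_{z'}^+$, there is $v'$ in the other such that
\[
y_l(v')=y_l(v)\quad(1\le l\le k),\qquad\|v-v'\|\ll\|v\|/R_1.
\]
In particular, $|v-v'|\ll\|v\|$.
\end{lemma}

\begin{proof}
Take the coordinate with the largest imaginary part $\eta$, and replace its real part by zero. By (C), $R_1\ll\|f_1\|\ll\eta$, and the metrics at $z$ and $z'$ are at distance $O(1/\eta)$. So the two norms are comparable, and the orthogonal projection of $v$ to the other positive space is within $O(\|v\|/R_1)$ of $v$.

It remains to correct the numbers $y_l=Q(\cdot,e_l)$. The space $U=\langle e_1,\dots,e_k\rangle$ is isotropic, so its projection to a positive space multiplies all lengths by $2^{-1/2}$. Hence every linear form on $U$ is the $Q$-pairing with a vector of that positive space of comparable norm. Adding such a vector gives $v'$. The last assertion follows from \eqref{diag}.
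\end{proof}

We now cut the cusp into dyadic pieces and slice along the coordinates of small range, as is usual in the geometry of numbers; compare \cite{Bh}.

\begin{proof}[Proof of Theorem~\ref{t1}]
Fix dyadic numbers $1\le\lambda_1\le\dots\le\lambda_r$. We first count the tuples in $\Lambda^r$ with $\|v_i\|\ll\lambda_i$ that are Hodge at a point with $R_1\ge Y$. Fix the dyadic sizes of all the numbers $\min(R_l,\lambda_r)$, and put $R=\min(R_1,\lambda_r)$. For each size of $R$ there are $O(\log^k(2+R))$ choices. By \eqref{diag} and Lemma~\ref{box},
\[
|y_l(v_i)|\ll\lambda_i/R_l,\qquad|\pi_kv_i|\ll\lambda_i,\qquad|x_l(v_i)|\ll\lambda_i\min(R_l,\lambda_i).
\]
There are $O(\prod_{i,l}\lambda_i/\min(R_l,\lambda_i))$ choices for the integers $y_l(v_i)$. Fix them, and rescale the box of the other $r(b-k)$ coordinates to a bounded cube.

Put $\epsilon=1/\min(R,\lambda_1)$. By Lemma~\ref{loop}, our tuples lie within $O(\epsilon)$ of the set of real tuples that have the same $y_l$ and lie in $V_{z'}^+$ for some $z'\in\Sigma'$. This set belongs to a definable family, and its dimension is at most
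\[
2rq-1+r(p-k)=r(b-k)-1.
\]
By (D), our tuples are covered by $\epsilon$-cubes of total volume $O(\epsilon)$. Before rescaling, these cubes have sides $\gg1$. Summing over the $y_l$ gives $O(\epsilon\prod\lambda_i^b)$ tuples. Since $R\ge\min(Y,\lambda_r)$, the sum over the dyadic sizes is
\[
\ll\Big(Y^{-1/2}+\frac{\lambda_r^{1/2}}{\lambda_1}\Big)\prod\lambda_i^b.
\]

A lattice with successive minima $\asymp\lambda_i$ has $\gg\lambda_r/\lambda_1$ bases of this size: start from a reduced basis and add multiples of $v_{i-1}$ to $v_i$. So the number of lattices in question is
\[
\ll\sum_{\prod\lambda_i\ll\sqrt n}\Big(Y^{-1/2}\frac{\lambda_1}{\lambda_r}+\lambda_r^{-1/2}\Big)\prod\lambda_i^b
\ll Y^{-1/2}n^{b/2}+n^{b/2-1/(4r)}\log^r(2n).
\]
This proves the theorem.
\end{proof}

\section{Embeddings with a given Gram matrix}

In this section and the next we assume $q\ge2$ and $p>2r$. The second inequality follows from the first and $rq<p$. Put
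\[
c=b-2r,\qquad\delta=\frac1{10r},\qquad\alpha_j=\max(0,j-\delta).
\]
Then $c\ge5$ and $c\ge k+1$.

A \emph{cell} on $V_i$ is the set of reduced metrics for which $R_{i+1},\dots,R_k$ lie in prescribed dyadic intervals. Let $P$ be a positive definite integral lattice, with covolume $D$ and successive minima $\mu_l$. An isometric map $X:P\to\Lambda_i$ \emph{belongs} to a cell if $XP\subset V^+$ for some metric of the cell. Let $H(X)$ be the covolume of $XP$ for the norm $|\cdot|$, and put $\nu(X)=H(X)/D^2$. In rank zero these numbers are $1$. Lemma~\ref{box}, applied to a reduced basis, gives
\begin{equation}\label{nu}
\nu(X)\ll\prod_l\min(1,R_{i+1}/\mu_l).
\end{equation}

The case $i=j=0$ of the next proposition says that no cell, however deep in the cusp, has more than the expected order of embeddings. The weight $\nu$ is needed for the induction.

\begin{prop}\label{count}
Let $0\le j\le i\le k$, and let $P$ have rank $\rho=r-i+j\ge0$. Put $b_i=b-2i$. Uniformly in $P$ and in the cell on $V_i$,
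\[
\sum_X\nu(X)^{\alpha_j}\ll D^{b_i-\rho-1},
\]
where $X$ runs over the isometric maps that belong to the cell.
\end{prop}

\begin{proof}
Note that $b_i-2\rho=c-2j$. We may assume $\rho\ge1$, and we use descending induction on $i$.

\emph{Step 1: the case $i=k$.} Here $\nu(X)\asymp1/D$, so we must show that there are $O(D^{b_k-\rho-1+\alpha_j})$ maps.

If $b_k\le4$, then $j\ge\rho+1$. The $l$-th vector of a reduced basis maps to a quadric inside a box of side $O(\mu_l)$. This leaves $O(D^{b_k-1})$ maps, which suffices.

If $b_k\ge5$, then $\Lambda_k$ is definite by Meyer's theorem. For $j=0$, (E) applies directly. For $j\ge1$, each $X$ extends to a primitive embedding of an integral overlattice of some index $t$, with $t^2\mid D^2$. There are $O(t^{\rho-1+\epsilon})$ overlattices of index $t$. By (E), the number of maps is
\[
\ll D^{\max(b_k-\rho-1,\ \rho-1)+\epsilon}.
\]
This suffices, because $\alpha_j>0$ and $b_k-2\rho+\alpha_j=c-j-\delta>0$.

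Now let $i<k$. Put $R=R_{i+1}$ and $\pi=\pi_{i+1}$. Let $x=x_{i+1}\circ X$ and $y=y_{i+1}\circ X$. These are elements of the dual lattice $P^\vee$.

\emph{Step 2: the maps with $y=0$.} By Lemma~\ref{box}, $\pi X$ is isometric and belongs to the induced cell. Also $H(X)\asymp H(\pi X)$ and $|x(v)|\ll|\pi Xv|$. Using a basis of $P$ reduced for the norm $|\pi Xv|$, we see that there are $O(H(\pi X))$ choices of $x$ for a given $\pi X$. So these maps contribute
\[
\ll D^2\sum_{\pi X}\nu(\pi X)^{\alpha_j+1}\ll D^{b_i-\rho-1},
\]
by the case $(i+1,j+1)$, since $\alpha_j+1\ge\alpha_{j+1}$ and $\nu\ll1$.

\emph{Step 3: the maps with a given $y\ne0$.} Write $y=g\xi$, with $g\ge1$ and $\xi$ primitive. Let $P'=\ker y$, of rank $\rho'=\rho-1$ and covolume $D'$. Choose $v_0\in P$ with $\xi(v_0)=1$, and let $v_*$ be its component orthogonal to $P'$. Put
\[
T=\|v_*\|=D/D',\qquad\theta=R\|y\|=Rg/T.
\]
By \eqref{diag}, $\theta\ll1$. By Lemma~\ref{box}, $X'=\pi X|_{P'}$ is isometric and belongs to the induced cell. Put $w=\pi Xv_0$. For $v\in P'$ we have
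\begin{equation}\label{eqs}
(v_0,v)=Q(w,X'v)+g\,x(v),\qquad(v_0,v_0)=Q(w)+2g\,x(v_0).
\end{equation}
So $X$ is determined by $y$, $X'$ and $w$. We fix $X'$ and count the vectors $w$.

Let $t$ be the index of $X'P'$ in its saturation. Let $\tau$ be the order of the kernel of $X'$ modulo $g$, so that $\tau\le\min(t,g^r)$. We claim that the number of classes $w$ modulo $g$ allowed by \eqref{eqs} is
\begin{equation}\label{cong}
\ll\tau\sigma_j\,g^{b_{i+1}-\rho},\qquad\text{where }\sigma_0=1,\quad\sigma_1=g^\delta,\quad\sigma_j=g\ \ (j\ge2).
\end{equation}
For $j\ge2$ this follows from the linear congruences alone. In general the number is at most
\[
g^{-\rho}\sum_{a\bmod g}\ \sum_{v\in P'/gP'}\Big|\sum_{w\bmod g}e^{2\pi\sqrt{-1}\,(aQ(w)+Q(w,X'v))/g}\Big|.
\]
Let $e=g/\gcd(a,g)$. The Gauss sum is $O((g/\sqrt e)^{b_{i+1}})$. It vanishes unless $Q(\cdot,X'v)\equiv0$ modulo $g/e$, which holds for $O(\tau e^{\rho'})$ classes $v$. There are at most $e$ values of $a$ for each $e$. So we obtain
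\[
O\Big(\tau g^{b_{i+1}-\rho}\sum_{e\mid g}e^{1-(c-2j)/2}\Big).
\]
Since $c\ge5$, this proves \eqref{cong} for $j=0,1$.

Next we count within one class. The vector $w_*=\pi Xv_*$ is a fixed translate of $w$. We have $|x(v_*)|\ll RT$, and $|x(v)|\ll|X'v|$ for $v\in P'_\R$. Equations \eqref{eqs}, with $v_*$ in place of $v_0$, therefore give
\begin{equation}\label{region}
\|w_*\|\ll T,\qquad|Q(w_*,X'v)|\ll g|X'v|,\qquad|Q(w_*)-T^2|\ll\theta T^2.
\end{equation}
The vectors of the cube $[0,g]^{b_{i+1}}$ have $\|\cdot\|\ll gR=\theta T$. Adding one of them to $w_*$ preserves \eqref{region}, with larger constants. So the number of $w$ in a class is at most $g^{-b_{i+1}}$ times the volume of a region of the form \eqref{region}.

To compute the volume, choose a metric $h$ of the cell on $V_{i+1}$ for which $X'P'\subset V^+$. Its volume form is determined by $Q$. The orthogonal complements of $X'P'_\R$ for $h$ and for $Q$ agree, and have dimension $b_i-\rho-1$. Put $J=H(X')/D'$. The second condition in \eqref{region} confines the component of $w_*$ in $X'P'_\R$ to an ellipsoid of volume $O(g^{\rho'}J)$ and diameter $O(\theta T)$. The other component lies in a ball of radius $O(T)$, and on it $Q=T^2(1+O(\theta))$. So it lies in a set of volume
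\begin{equation}\label{shell}
\ll\theta\,T^{b_i-\rho-1}.
\end{equation}
If the complement is zero, then \eqref{region} forces $\theta\gg1$, and the bound still holds. Combining this with \eqref{cong}, and using $\theta/g=R/T$, we find that the number of $w$ is
\begin{equation}\label{wcount}
\ll\tau\sigma_j\,JR\,T^{b_i-\rho-2}.
\end{equation}

\emph{Step 4: summation over $X'$.} We have $H(X)\ll H(X')|Xv_*|\ll H(X')RT$. Hence $\nu(X)\ll\nu(X')/g$. Put $\kappa=1$ if $j=0$, and $\kappa=1-2\delta$ otherwise. Since $\tau\le t^\kappa g^{r(1-\kappa)}$, the choice of $\delta$ gives
\[
g^{-\alpha_j}\tau\sigma_j\le t^\kappa.
\]
We claim that
\begin{equation}\label{over}
\sum_{X'}t^\kappa\nu(X')^{\alpha_j}\ll (D')^{b_i-\rho-2}.
\end{equation}
This is clear if $\rho'=0$. Otherwise $X'$ extends to an embedding $\tilde X$ of an overlattice of index $t$, with $\nu(X')=\nu(\tilde X)/t$. Apply the case $(i+1,j)$ to each overlattice. The left side of \eqref{over} is then at most a constant times the right side times
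\[
\sum_t t^{\epsilon+\kappa-\alpha_j-(c-2j)}.
\]
For $j=0$ the exponent is at most $\epsilon-4$. For $j\ge1$ it is $\epsilon+1-\delta-(c-j)$, and $c-j\ge2$ because $j<k$. So the series converges for small $\epsilon$, and \eqref{over} follows.

Put $\Pi=\prod_{l<\rho}\min(R,\mu_l)$. Since $\|y\|\ll1/R$, every vector of $P$ shorter than a small multiple of $R$ lies in $P'$. Hence
\begin{equation}\label{minima}
\min(R,\mu_l(P'))\ll\min(R,\mu_l)\qquad(l<\rho),
\end{equation}
and Lemma~\ref{box} gives $J\ll\Pi$. By \eqref{wcount} and \eqref{over}, each $y$ contributes $O(\Pi RD^{b_i-\rho-2})$.

\emph{Step 5: summation over $y$.} Let $\theta_0\ll1$. If $\theta\le\theta_0$, the values of $y$ on a reduced basis are $O(\theta_0\mu_l/R)$. Such a $y$ can be nonzero only if $\theta_0\mu_\rho/R\gg1$. So there are $O(\theta_0D/(R\Pi))$ nonzero $y$ with $\theta\le\theta_0$, and they contribute
\begin{equation}\label{small}
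\ll\theta_0D^{b_i-\rho-1}.
\end{equation}
Taking $\theta_0\asymp1$ completes the induction.
\end{proof}

Now let $P$ have rank $r$. Let $X:P\to\Lambda$ be isometric, with image in the positive space of a reduced metric. We say that $X$ has \emph{type} $j$ if $j$ is maximal with $y_1\circ X=\dots=y_j\circ X=0$. Put $R=R_{j+1}$; then $R\ll\mu_r$.

Fix $j$ and a cell on $V_j$. As in Step 2, each $\pi_jX$ comes from $O(H(\pi_jX)^j)$ maps $X$. By Proposition~\ref{count} with $i=j$, and by \eqref{nu}, the number of maps of type $j$ for this cell is
\begin{equation}\label{type}
\ll D^{2j}\sum_{\pi_jX}\nu(\pi_jX)^j\ll
\begin{cases}
D^{b-r-1},&j=0,\\
(R/\mu_r)^\delta D^{b-r-1},&j\ge1.
\end{cases}
\end{equation}

\section{A saving deep in the cusp}

We improve \eqref{type} when $R$ is large. Let $j<k$, and put $\gamma=1/(4k)$. For $r\ge2$, the saving comes from an approximate bilinear relation between any two Hodge classes.

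\begin{lemma}\label{two}
Let $r\ge2$ and $B=\min(R,\mu_{r-1})$. The number of maps of type $j$ for a given cell is $O(B^{-\gamma/2}D^{b-r-1})$.
\end{lemma}

\begin{proof}
We may assume that $B$ is large. We return to Steps 3--5 with $i=j$. By \eqref{small}, the terms with $\theta\le B^{-\gamma/2}$ satisfy the bound. So do those with $J\le B^{-\gamma}\Pi$. For the remaining terms it suffices to replace the factor $\theta$ in \eqref{shell} by $B^{-\gamma}$.

Let $v$ be the last vector of a reduced basis of $P'$. From $J>B^{-\gamma}\Pi$, Hadamard's inequality, Lemma~\ref{box} and \eqref{minima}, we get
\[
|X'v|\gg B^{1-\gamma}\|v\|.
\]
Let $u$ be the isometry in \eqref{red} for the metric $h$ of Step 3, and put $\tilde y_l=y_l(uX'v)$. By \eqref{pos}, there is $l\ge j+2$ with $R_l^2|\tilde y_l|\gg B^{1-\gamma}\|v\|$. Then some integer $y_{l'}(X'v)$ with $l'\le l$ is nonzero, so $R_l\ll\min(R,\|v\|)\ll B$. Also $R_l|\tilde y_l|\le\|v\|$. Therefore
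\begin{equation}\label{large}
R_l\gg B^{1-\gamma},\qquad R_l|\tilde y_l|\gg B^{-\gamma}\|v\|.
\end{equation}
Choose $a$ with $l\le a\le k$ and $G=R_a/R_{a+1}\gg B^{3\gamma}$. These choices depend only on $X'$ and the cell.

Let $E$ be the operator on $V_j$ that is $0$ on $e_{j+1},\dots,e_a$, is $1$ on $V_a$, and is $2$ on $f_{j+1},\dots,f_a$. For any metric of the cell, $uEu^{-1}-E$ is bounded and strictly block triangular. So its operator norm for \eqref{diag} is $O(1/G)$. By \eqref{pos}, $Q(Euv',uv'')=Q(v',v'')$ for $v',v''\in V^+$. Hence
\[
Q(Ev',v'')=Q(v',v'')+O(\|v'\|\,\|v''\|/G).
\]
Apply this to the orthogonal vectors $Xv$ and $Xv_*$. With $\phi=EXv=EX'v\in V_{j+1}$, we obtain
\begin{equation}\label{slab}
|Q(\phi,w_*)|\ll\|v\|\,T/G.
\end{equation}
Since $g|\phi|\ll gR_{a+1}\|v\|\ll\|v\|T/G$, condition \eqref{slab} is also preserved when we add the cube of Step 3.

For the metric $h$, the component of $\phi$ orthogonal to $V^+$ has norm at least $R_l|\tilde y_l|-O(\|v\|/G)$. By \eqref{large} this is $\gg B^{-\gamma}\|v\|$. Fix the component of $w_*$ in $X'P'_\R\subset V^+$. Then \eqref{slab} confines the other component to a slab of width $O(TB^\gamma/G)=O(TB^{-\gamma})$, inside a ball of radius $O(T)$. This is the required improvement of \eqref{shell}.
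\end{proof}

For $r=1$ we use the period map again. Here $\dim S=q$.

\begin{lemma}\label{one}
Let $r=1$ and $k<p$. Consider the vectors $v\in\Lambda$ of type $j$ with $Q(v)=D^2$ that are Hodge at a point of $\Sigma$ whose metric is reduced and induces a metric in a given cell. Their number is $O(R^{-1/4}D^{b-2})$.
\end{lemma}

\begin{proof}
Put $g=|y_{j+1}(v)|$ and $\epsilon=R^{-1/2}$. By \eqref{small} we may assume $\epsilon D/R\le g\ll D/R$. Fix all the $y_l$. The coordinate $x_{j+1}$ is determined by the remaining $b-k-1$ coordinates. These lie in a box with sides of order $DR$ for $x_l$ with $l\le j$, of order $DR_l$ for $x_l$ with $l>j+1$, and of order $D$ in $V_k$.

Let $z'$ and $v'$ be given by Lemma~\ref{loop}. Then $Q(v')=D^2(1+O(1/R))$. The vectors of $V_{z'}^+$ with the given $y_l$ form a Euclidean affine space of dimension $p-k\ge1$. In it, let $v''$ be a point nearest to $v'$ on the sphere $Q=D^2$. If that sphere is empty, let $v''$ be the point of least norm. In both cases $\|v'-v''\|\ll\epsilon D$.

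All the coordinates $y_l$ of $v'-v''$ vanish. Apply Lemma~\ref{loop} to this vector, and then Lemma~\ref{box} with $j=k$. This gives $|v'-v''|\ll D$. Thus
\[
\|v-v''\|\ll\epsilon D,\qquad|v-v''|\ll D.
\]
After rescaling the box to a bounded cube, $v$ is therefore within $O(\epsilon)$ of $v''$. The possible $v''$ form a member of a definable family, of dimension at most
\[
(2q-1)+(p-k-1)=b-k-2.
\]
By (D), our vectors are covered by $\epsilon$-cubes of total volume $O(\epsilon)$.

Before rescaling, these cubes have sides $\gg\epsilon D\gg g$. So we may impose the congruence $Q(\pi_{j+1}v)\equiv D^2\pmod g$ in each cube, gaining its density for the given $y_l$. Now sum over the $y_l$ with $l>j+1$. They run over intervals of length $\asymp D/R_l\gg g$, so by \eqref{cong} the average density is $O(\sigma_j/g)$. Since $\sigma_j\le g^j\ll(D/R)^j$, the count for a given $g$ is
\[
\ll\epsilon\,(DR)^jD^{b-2j-2}\sigma_j/g\ll\epsilon D^{b-2}/g.
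\]
The sum of $1/g$ over our range is $O(\log(2+R))$, and the lemma follows.
\end{proof}

\section{Proofs of Theorems~\ref{t2} and~\ref{t3}}

\begin{proof}[Proof of Theorem~\ref{t2}(ii) and (iii)]
By (i) we may assume $q\ge2$. Let $P$ be the lattice with Gram matrix $M_n$, rescaled by the fixed integer of Section 3. By (E), $a(M_n)\asymp D^{b-r-1}$. We count the embeddings that are Hodge at a point with $R_1\ge Y$, by type and by cell. For each dyadic size of $R\ll\mu_r$ there are $O(\log^k(2+R))$ cells.

By \eqref{type}, the cells with $j\ge1$ and $R\le\mu_r^{1/2}$ contribute
\[
\ll\mu_r^{-\delta/2}\log^k(2\mu_r)\,D^{b-r-1}=o(D^{b-r-1}).
\]
This includes the type $j=k$. All other cells have $R\gg Y'=\min(Y,\mu_r^{1/2})$. By Lemmas~\ref{two} and~\ref{one}, they contribute
\[
\ll\Big((Y')^{-\gamma/4}+\mu_{r-1}^{-\gamma/2}\log^{k+1}(2\mu_r)\Big)D^{b-r-1},
\]
where the second term is absent if $r=1$. In case (iii) that term tends to zero, since $\mu_r\ll D$ and $50q^2>8k(k+1)$. The upper limit of the normalized count is therefore $O(Y^{-\gamma/4})$. By the reduction in Section 3, this proves the theorem.
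\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
Let $S'$ be a very general linear section of $S$ of dimension $rq$. By Bertini's theorem, for every $M$ the transverse pairs on $S'$ are exactly its intersection points with the generically reduced components of dimension $d-rq$. So their number is $\deg Z(M)$. By (B),
\[
\int_{S'}c_q^r=\int_Sc_q^r\wedge\omega_0^{d-rq}.
\]
The first assertion now follows from Theorem~\ref{t2}.

For the second, note that \eqref{type} does not use the dimension of $S$. Summing it over all types and cells, we find that $O(D^{b-r-1}\log^k(2D))$ embeddings are Hodge somewhere on $\Sigma$. The total degree of the components of a given dimension is the number of isolated points of the locus on a general linear section of that codimension. By (D), each embedding accounts for a bounded number of these points, uniformly in the linear section. Since $k\le2q$, the bound follows.
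\end{proof}

\begin{thebibliography}{99}

\bibitem{BGST} B. Bakker, T. Grimm, C. Schnell and J. Tsimerman, Finiteness for self-dual classes in integral variations of Hodge structure, arXiv:2112.06995.

\bibitem{BKT} B. Bakker, B. Klingler and J. Tsimerman, Tame topology of arithmetic quotients and algebraicity of Hodge loci, \emph{J. Amer. Math. Soc.} 33 (2020); erratum, 36 (2023).

\bibitem{Bh} M. Bhargava, The density of discriminants of quartic rings and fields, \emph{Ann. of Math.} 162 (2005).

\bibitem{CDK} E. Cattani, P. Deligne and A. Kaplan, On the locus of Hodge classes, \emph{J. Amer. Math. Soc.} 8 (1995).

\bibitem{CKS} E. Cattani, A. Kaplan and W. Schmid, Degeneration of Hodge structures, \emph{Ann. of Math.} 123 (1986).

\bibitem{F} W. Fulton, \emph{Intersection Theory}, second edition, Springer, 1998.

\bibitem{G} P. Griffiths, Periods of integrals on algebraic manifolds, III, \emph{Publ. Math. IH\'ES} 38 (1970).

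\bibitem{Ki} Y. Kitaoka, \emph{Arithmetic of Quadratic Forms}, Cambridge University Press, 1993.

\bibitem{Ko} J. Koll\'ar, Subadditivity of the Kodaira dimension: fibers of general type, \emph{Adv. Stud. Pure Math.} 10 (1987).

\bibitem{LD} Z. Lu and M. Douglas, Gauss-Bonnet-Chern theorem on moduli space, \emph{Math. Ann.} 357 (2013).

\bibitem{LN} Z. Lu and E. Natsukawa, On the Weil-Petersson geometry of Calabi-Yau moduli, arXiv preprint, 2005.

\bibitem{LS} Z. Lu and X. Sun, On the Weil-Petersson volume and the first Chern class of the moduli space of Calabi-Yau manifolds, \emph{Comm. Math. Phys.} 261 (2006).

\bibitem{Mu} D. Mumford, Hirzebruch's proportionality theorem in the non-compact case, \emph{Invent. Math.} 42 (1977).

\bibitem{Si} C. L. Siegel, Indefinite quadratische Formen und Funktionentheorie I, II, \emph{Math. Ann.} 124 (1951--52).

\bibitem{T} S. Tayou, On the equidistribution of some Hodge loci, \emph{J. Reine Angew. Math.} 762 (2020).

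\bibitem{TT} S. Tayou and N. Tholozan, Equidistribution of Hodge loci II, \emph{Compos. Math.} 159 (2023); arXiv:2103.15717.

\bibitem{U} D. Urbanik, Degrees of Hodge loci, arXiv:2412.08924.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
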